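\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\bV}{\mathbb V}
\newcommand{\bO}{\mathbb O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Gd}{\check G}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\Pd}{\check\Phi}
\newcommand{\Nt}{\widetilde{\mathcal N}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\KL}{\mathrm{KL}}
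\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\sgn}{\on{sgn}}
\newcommand{\sh}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rthm}[thm]{Rank Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exs}[thm]{Examples}

\title{A Feigin-Frenkel theorem above the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the algebra of self-extensions of the simple vacuum module over an affine Kac-Moody algebra, for every simple Lie algebra and every rational level above the critical one. The level determines a nilpotent element in a Langlands dual Lie algebra. The self-extensions are the invariants, under the reductive part of its centralizer, in the enveloping algebra of the nilradical of the centralizer.
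\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} The Feigin-Frenkel theorem expresses the endomorphisms of the critical level vacuum module through the Langlands dual group. In this article we do the same for the derived endomorphisms of the simple vacuum module above the critical level (Theorem \ref{t:main}).

\subsection{} Let $\fg$ be a simple Lie algebra over $\bC$, with simply-connected group $G$, roots $\Phi$, Weyl group $W$, half-sum of positive roots $\rho$, dual Coxeter number $h^\vee$ and lacing number $r\in\{1,2,3\}$. We normalize the invariant form so that long roots have square length $2$.

For $k\in\bC$, let $\KL_k$ be the abelian category of smooth level $k$ modules over the affine algebra $\hat\fg$ on which $\fg[[t]]$ integrates to $G(O)=G(\bC[[t]])$. No finiteness is imposed. This category contains the vacuum module $\bV$ and its simple quotient $\bL$, which is the simple affine vertex algebra $L_k(\fg)$. Extensions between its objects are taken in $\KL_k$.

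\subsection{} At the critical level $k=-h^\vee$, the algebra $\on{End}(\bV)$ is the algebra of functions on opers for the dual group \cite{ff}, and the full $\Ext$ algebra consists of differential forms on opers \cite{ft}. Raskin \cite{raskin}, building on \cite{bd}, obtained the first of these isomorphisms from geometric Satake, by proving a vanishing theorem and then applying the Tannakian formalism.

At other levels $\bV$ has no higher self-extensions. If $k+h^\vee\notin\mathbb Q_{\geq0}$, this is because $\bV=\bL$ is both a standard and a costandard module. If $k+h^\vee\in\mathbb Q_{>0}$, it is because $\bV$ is projective. In the second case, however, $\bV$ is rarely simple \cite{gk}, and we will find the dual group in the self-extensions of $\bL$. From now on:
\[
k+h^\vee=p/q,\qquad p,q\in\bZ_{>0}\text{ coprime.}
\]

\subsection{}\label{ss:dual} Define a root system in the weight space of $\fg$ by:
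\[
\Pd=\{2\alpha/(\alpha,\alpha):\alpha\in\Phi\}\ \text{ if }\gcd(q,r)=1,\qquad\qquad \Pd=\Phi\ \text{ if }r\mid q.
\]
Let $\Gd$ be the adjoint group with roots $\Pd$, let $\gd$ be its Lie algebra, and let $\cN\subset\gd\simeq\gd^*$ be the nilpotent cone. At integer levels $\Gd$ is the usual Langlands dual of $G$.

We regard $\lambda:=\rho/p$ as a weight for $\gd$. Its integral roots form a subsystem $\Pd_\lambda=\{\beta\in\Pd:\langle\lambda,\beta^\vee\rangle\in\bZ\}$. Let $I_\lambda\subset U(\gd)$ be the maximal ideal with infinitesimal character $\lambda$. Its associated variety is the closure of one nilpotent orbit $\bO$, whose codimension in $\cN$ is $|\Pd_\lambda|$ (\cite{joseph}, \cite{jantzen}). Section \ref{s:rank} determines $\bO$ explicitly in all cases.

Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\bO$. The centralizer $Z$ of $e$ in $\Gd$ is the semidirect product of its unipotent radical with the reductive group $Z_0$ centralizing the triple. Let $\fu=\bigoplus_{j\geq1}\fu_j$ be the Lie algebra of the unipotent radical, graded by the eigenvalues of $h$. This also grades $U(\fu)$.

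\begin{thm}\label{t:main}
There is an isomorphism of graded algebras:
\[
\Ext^\bullet(\bL,\bL)\simeq U(\fu)^{Z_0}.
\]
More generally, there are pairwise non-isomorphic simple objects $\bL_E\in\KL_k$, indexed by the irreducible representations $E$ of $Z_0$ and with $\bL_{\mathrm{triv}}=\bL$, together with isomorphisms:
\[
\Ext^n(\bL_E,\bL_{E'})\simeq\Hom_{Z_0}(E,U(\fu)_n\otimes E').
\]
They carry the Yoneda product to the composition of $Z_0$-equivariant $U(\fu)$-linear maps between the modules $U(\fu)\otimes E$.
\end{thm}

\begin{exs}
\begin{enumerate}
\item At admissible levels $\Pd_\lambda$ is empty and $e$ is regular. We get a polynomial algebra with generators in degrees twice the exponents.
\item For $\fg=E_8$ and $k=-6$, the element $e$ is subregular and $Z_0$ is trivial. The $\Ext$ algebra is the enveloping algebra of a $10$-dimensional nilpotent Lie algebra. By \cite{kurtzke}, it is not commutative.
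\item For $\fg=E_8$ and $k=-24$, the orbit is $E_8(a_7)$. Here $\dim\fu=40$ and $Z_0=S_5$.
\end{enumerate}
\end{exs}

\begin{cor}\label{c:main}
\begin{enumerate}
\item The algebra $\Ext^\bullet(\bL,\bL)$ is a finitely generated Noetherian domain and vanishes in odd degrees.
\item With $\bL'$ running over the simple objects of $\KL_k$, we have:
\[
\sum_{\bL'}\big(\dim\Ext^1(\bL,\bL')\big)^2=\dim\fu_2^{Z_0}+\dim(\on{Sym}^2\fu_1)^{Z_0}.
\]
\end{enumerate}
\end{cor}

\begin{rem}
The groups $\Ext^1(\bL,\bL')$ count generators of the maximal ideal of $\bV$. These generators are studied through Kazhdan-Lusztig combinatorics in \cite{jin} and \cite{maximal}, which gives an independent check. For $\mathfrak{sl}_n$ with $2\leq p<n$, write $n=cp+s$ with $0\leq s<p$. Then $e$ has Jordan type $(p^c,s)$, and the right hand side of (2) is $1+\mathbf 1_{s\geq2}+\mathbf 1_{s=p-1}$. This is the number of generators found in \cite{jin} Theorem 1.1.
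\end{rem}

\subsection{} At $k=0$, the algebra $\Ext^\bullet(\bL,\bL)$ is the cohomology of the affine Grassmannian, and the first assertion of Theorem \ref{t:main} is Ginzburg's description of that ring \cite{ginzburg}. Admissible levels reduce to this case by \cite{fiebig}. What is new, to our knowledge, is the non-admissible case, in which the block of $\bL$ is singular and $e$ is not regular.

Several earlier works point in this direction. Bezrukavnikov \cite{b09} related cell subquotients of categories of sheaves on affine flags to centralizers of nilpotent elements. Bezrukavnikov, Kac and Krylov \cite{bkk} used the Springer resolution to compute characters of $\bL$ in subregular cases. Shan, Yan and Zhao (see \cite{syz}) attach a dual nilpotent orbit to the level in simply-laced type, and use it to predict the associated variety and the simple modules of $\bL$. Orbits attached to an integer $p$ in this way also appear in \cite{arakawa} and \cite{bnpp}. When the set $J$ introduced below consists of finite simple reflections, our category $\cA_J$ is closely related to the parabolic exotic sheaves of \cite{acr}; we must allow arbitrary $J$.

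\subsection{} We argue as follows. The Koszul dualities of \cite{svv} and \cite{by} turn extensions between simple modules into maps between projective objects in a category $\cA_J$ of Whittaker sheaves. By \cite{ab}, these sheaves are complexes on the Springer resolution of $\Gd$. Let $X$ be the one corresponding to $\bL$.

The main step is to show that $\Hom(X,-)$ becomes exact over $\bO$. As in \cite{raskin}, the vanishing comes from playing a duality against a bound on cohomological degrees. Grothendieck duality confines $\RHom(X,-)$ over $\bO$ to degrees between $0$ and $\on{codim}\bO$. This complex also has the cohomology of a flag variety as a tensor factor, and that factor already occupies the whole range. A computation with primitive ideals then shows that $\on{End}(X)$ has rank one along $\bO$. Together these facts exhibit $\Rep(Z)$ as a quotient of $\cA_J$.

The resulting isomorphisms depend on choices. Geometric Satake enters only on the Koszul dual side, and we make no assertion about Hecke functors on $\KL_k$.

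\subsection{} Section \ref{s:rep} sets up the block of $\bL$ and its Koszul dual. Section \ref{s:whit} passes to sheaves and states the Rank Theorem. Section \ref{s:birth} contains the vanishing argument, and Section \ref{s:proof} deduces Theorem \ref{t:main}. The Rank Theorem is proved in Section \ref{s:rank}; this is the only place where we treat the types separately.

\section{Representation theory above the critical level}\label{s:rep}

\subsection{}\label{ss:weyl} Let $\Wa=W\ltimes\bZ\Pd$ be the group generated by the reflections in the hyperplanes $\langle-,\beta^\vee\rangle=n$, for $\beta\in\Pd$ and $n\in\bZ$. We write $t_\nu$ for translation by $\nu$.

A real root $\alpha+n\delta$ of $\hat\fg$ is integral for the highest weight of $\bV$ exactly when $2n/(q(\alpha,\alpha))\in\bZ$. Its reflection fixes the $\rho$-shifted weights $\mu$ with $(\mu/p,\alpha)=-n/q$. Thus, after dividing shifted weights by $p$, the integral Weyl group of $\bV$ becomes $\Wa$, and the highest weight of $\bV$ becomes $\lambda$.

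Let $\lambda_0$ be the point of $\Wa\lambda$ in the closed fundamental alcove. Its stabilizer $W_J$ is generated by a proper subset $J$ of the simple reflections. Let $w_J$ be its longest element and put $d=\ell(w_J)$. With $W_\lambda$ the Weyl group of $\Pd_\lambda$, we have:
\begin{equation}\label{eq:stab}
\on{Stab}_{\Wa}(\lambda)=\{t_{\lambda-w\lambda}\,w:w\in W_\lambda\}.
\end{equation}
Counting reflections gives $2d=|\Pd_\lambda|=\on{codim}_{\cN}\bO$.

\subsection{} Let $\Lambda$ be the set of $x\in\Wa$ which are minimal in $WxW_J$ and satisfy $W\cap xW_Jx^{-1}=1$, with the Bruhat order. The map $x\mapsto x\lambda_0$ identifies $\Lambda$ with the strictly dominant points of $\Wa\lambda$. Let $\bL_x\in\KL_k$ be the simple module of highest weight $p\cdot x\lambda_0-\rho$. Define $x_0\in\Lambda$ by $x_0\lambda_0=\lambda$, so that $\bL_{x_0}=\bL$.

The element $x_0$ is minimal in $\Lambda$. Indeed, $x\leq y$ implies $|x\lambda_0|\leq|y\lambda_0|$, and $\rho$ is the unique shortest strictly dominant integral weight.

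Any element of $\Wa$ lies below all sufficiently long elements. We may therefore choose a cofinal sequence $w_1<w_2<\cdots$ in $\Lambda$. Put $\Lambda_i=\{x\in\Lambda:x\leq w_i\}$.

\subsection{} Let $\cC$ be the direct summand of $\KL_k$ whose simple objects are the $\bL_x$. Grading modules by the generalized eigenvalues of the Sugawara operator $L_0$ identifies $\cC$ with the $\fg$-integrable part of a positive level block of category $\cO$ (see \cite{soergel}). Each $\bL_x$ has a projective cover $Q_x\in\cC$ with a finite filtration by Weyl modules, and these covers generate $\cC$. Hence $\cC$ is the category of modules over the algebra with local units $A=\bigoplus_{x,y}\Hom(Q_x,Q_y)^{\mathrm{op}}$.

Let $A_i\subset A$ be the finite-dimensional algebra obtained by restricting to $x,y\in\Lambda_i$. Its modules form a quotient category of $\cC$, and we set:
\[
\sE_i=\bigoplus_{x,y\in\Lambda_i}\Ext^\bullet_{A_i}(\bL_x,\bL_y).
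\]
The quotient functors give algebra maps $\sE_{i+1}\to\sE_i$. Contragredient duality fixes simple modules, so it identifies $\sE_i$ with its opposite algebra.

\begin{lem}\label{l:limit}
We have $\Ext^n(\bL_x,\bL_y)=\varprojlim_i\Ext^n_{A_i}(\bL_x,\bL_y)$, compatibly with products.
\end{lem}

\begin{proof}
Use bar resolutions relative to the span of the idempotents. The resolution of $\bL_x$ over $A$ is the union of its resolutions over the $A_i$. The complex computing the left hand side is therefore the inverse limit of the complexes for the $A_i$. The latter have finite-dimensional terms, so the limit commutes with cohomology. The comparison maps come from exact functors and thus respect products.
\end{proof}

\subsection{} Let $G'$ be the simply-connected group with coroots $\Pd$. Its dual group is $\Gd$ and its affine Weyl group is $\Wa$. Let $\cO^-$ be an integral negative level block of category $\cO$ for the untwisted affine algebra of $G'$, chosen so that its antidominant weight has stabilizer $W$. We index its simple objects by the set ${}^f\Wa$ of elements $y$ which are minimal in $Wy$, letting $y^{-1}$ act on the antidominant weight.

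Let $\cO^-_i$ be the category of finite length objects with constituents indexed by $y\leq w_iw_J$. Let $\cO^-_{J,i}\subset\cO^-_i$ be its $J$-parabolic subcategory. This is the Serre subcategory generated by the simple objects with $y=xw_J$, $x\in\Lambda_i$.

\begin{thm}[Shan-Varagnolo-Vasserot, Fiebig]\label{t:svv}
The algebra $\sE_i$ is finite-dimensional and generated in degrees $0$ and $1$. It is isomorphic to the basic algebra of $\cO^-_{J,i}$, with the idempotent of $x$ going to that of $xw_J$.
\end{thm}

\begin{proof}
By \cite{fiebig}, a non-critical block with a dominant weight of finite stabilizer depends only on its integral Coxeter system and that stabilizer. The equivalence preserves the labels of simple objects, and $\fg$-integrability is a condition on these labels. So $\cC$ is equivalent to the $W$-parabolic, $J$-singular integral block at positive level for $G'$.

By the main theorem of \cite{svv}, each truncation of a parabolic singular block at positive level is Koszul. Its Koszul dual is the corresponding truncation at negative level, with the parabolic and singular types exchanged and the labels inverted. Applied to $A_i$, this is the assertion.
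\end{proof}

\section{Whittaker sheaves}\label{s:whit}

\subsection{} Let $\Fl$ be the affine flag variety of $G'$ over the algebraic closure of a finite field. We fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\bC$. Let $\cA$ be the category of Iwahori-Whittaker perverse sheaves on $\Fl$ from \cite{ab}. It is a highest weight category, with standard objects $\Delta_y$ and simple objects $\IC_y$ indexed by ${}^f\Wa$. Let $\cA_i$ be the Serre subcategory generated by the $\IC_y$ with $y\leq w_iw_J$.

\begin{prop}\label{p:compare}
There is an equivalence $\cO^-_i\simeq\cA_i$ preserving labels.
\end{prop}

\begin{proof}
Both are finite highest weight categories on the same poset, so it suffices to identify their Ringel dual algebras together with their idempotents. Let $B_i$ be the $\Ext$ algebra of the sum of the intersection complexes of the Iwahori orbits in the affine Grassmannian of $G'$ indexed by this poset. It does not depend on the ground field (\cite{bbd} 6.1), and Verdier duality identifies it with its opposite.

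The Ringel dual of $\cO^-_i$ is the truncated $W$-singular block at positive level (\cite{soergel}, \cite{svv}). By \cite{svv}, its basic algebra is the $\Ext$ algebra of the simple objects of the truncated $W$-parabolic regular block at negative level. Localization at negative level identifies this with $B_i$, as in \emph{loc. cit.} On the other hand, the parabolic-Whittaker duality of \cite{by} Section 5 takes these intersection complexes to the indecomposable tilting objects of $\cA_i$. It identifies $B_i$ with the endomorphism algebra of their sum.
\end{proof}

\subsection{}\label{ss:ab} Let $\Nt\to\cN$ be the Springer resolution. The group $\bG_m$ acts on both spaces, with $t$ dilating by $t^2$. We use the following known facts.

\begin{enumerate}
\item[(a)] By \cite{ab}, $D^b(\cA)$ is a full subcategory of the constructible derived category of $\Fl$, and it is equivalent to $D^b\Coh^{\Gd}(\Nt)$. Tensoring with $V\in\Rep(\Gd)$ corresponds to convolution with a central sheaf of \cite{gaitsgory}, and is an exact functor on $\cA$.

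\item[(b)] Also by \cite{ab}, $K_0(\cA)=\sgn\otimes_{\bZ[W]}\bZ[\Wa]$. Here $[\Delta_y]=(-1)^{\ell(y)}\otimes y$, and the line bundle $\cO(\nu)$ has class $1\otimes t_\nu$. Thus tensoring with $V$ acts by the central element $z_V=\sum_\nu\dim V(\nu)\,t_\nu$, where $V(\nu)$ is the weight space. The $[\Delta_y]$ are orthonormal for the Euler form.

\item[(c)] By \cite{b06}, the $t$-structure with heart $\cA$ lifts to $D^b\Coh^{\Gd\times\bG_m}(\Nt)$, and simple objects lift. Denote the new heart by $\cA^{gr}$. There are lifts of the $\IC_y$, and a generator $\sh1$ of the character group of $\bG_m$, such that:
\begin{equation}\label{eq:pure}
\Ext^1_{\cA^{gr}}(\IC_y,\IC_{y'}\sh n)=0\quad\text{unless }n=1.
\end{equation}
\end{enumerate}

To extract \eqref{eq:pure} from \cite{b06}, use the functor of \cite{abg} to the derived category of quantum group modules. It is faithful and turns $\sh1$ into $[-1]$. By \cite{b06} Theorem 2, suitable lifts of the $\IC_y$ go to tilting modules $T_y$. The group in \eqref{eq:pure} then embeds in $\Ext^{1-n}(T_y,T_{y'})$, which vanishes for $n\neq1$.

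\subsection{} Let $\pi:\Fl\to\Fl_J$ be the projection to the partial affine flag variety of type $J$. Its fiber $\cB_J$ is a flag variety of dimension $d$. The cohomology of $\cB_J$ is even, has total dimension $|W_J|$, and is generated by Chern classes of line bundles on $\Fl$. By Leray-Hirsch and the projection formula, there is an isomorphism:
\begin{equation}\label{eq:lh}
\Hom^n(\pi^*\mathcal F,\pi^*\mathcal G)\simeq\bigoplus_j\Hom^{n-j}(\mathcal F,\mathcal G)\otimes H^j(\cB_J),
\end{equation}
functorial in the complexes $\mathcal F$ and $\mathcal G$ on $\Fl_J$.

The orbits in $\Fl_J$ which support Whittaker sheaves are indexed by $\Lambda$. By \cite{bbd} 4.2.6 and the case $n=1$ of \eqref{eq:lh}, the functor $\pi^*[d]$ identifies Iwahori-Whittaker perverse sheaves on $\Fl_J$ with a Serre subcategory $\cA_J\subset\cA$. Its simple objects are:
\[
X_x:=\IC_{xw_J},\qquad x\in\Lambda.
\]
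We abbreviate $X=X_{x_0}$. Let $\cP\subset\cA^{gr}$ be the preimage of $\cA_J$. We regard the $X_x$ as objects of $\cP$ by means of (c).

\begin{lem}\label{l:euler}
The subcategory $\cA_J$ is stable under tensoring with $V\in\Rep(\Gd)$, and:
\[
\sum_n(-1)^n\dim\Ext^n_{\cA}(X,V\otimes X)=|W_J|\sum_{w\in W_\lambda}\sgn(w)\dim V(w\lambda-\lambda).
\]
\end{lem}

\begin{proof}
Let $b_J$ be the sum of the elements of $W_J$. The pullback of the standard sheaf on $\Fl_J$ indexed by $x$ has class $\pm1\otimes xb_J$. Moreover, $1\otimes xb_J=0$ whenever $W\cap xW_Jx^{-1}\neq1$, since this group is generated by reflections. Hence $K_0(\cA_J)=K_0(\cA)b_J$, which is stable under $z_V$. Membership in a Serre subcategory can be read off from the class of an object, so the first claim follows.

As $x_0$ is minimal, its standard sheaf on $\Fl_J$ is simple. Therefore $[X]=\pm1\otimes x_0b_J=\pm1\otimes b\,x_0$, where $b$ is the sum of the elements of \eqref{eq:stab}. Right multiplication by $\Wa$ preserves the Euler form $\chi$, and $b^2=|W_J|b$. So the left hand side equals $|W_J|\,\chi(1\otimes1,1\otimes z_Vb)$. A term $t_{\nu+\lambda-w\lambda}w$ of $z_Vb$ contributes only if $\nu=w\lambda-\lambda$, and then with sign $\sgn(w)$.
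\end{proof}

Substituting $w^{-1}$ for $w$ shows that the sum on the right is the same for $V$ and $V^*$. Sign conventions for line bundles therefore play no role below.

\subsection{}\label{ss:proj} Let $\cP_i\subset\cP$ be the Serre subcategory generated by the $X_x\sh n$ with $x\in\Lambda_i$. The projective cover of $X_x$ in $\cA_J\cap\cA_i$ is built from $X_x$ by finitely many universal extensions by semisimple objects. Since $\Ext^1$ in $\cA$ is the sum of the graded $\Ext^1$ groups, this construction lifts and gives a projective cover $P_{x,i}$ in $\cP_i$. By \eqref{eq:pure} and induction, its $n$th radical layer is a sum of objects $X_y\sh n$. Thus:
\[
\sD_i=\bigoplus_{n}\bigoplus_{x,y\in\Lambda_i}\Hom(P_{x,i}\sh n,P_{y,i})
\]
is the basic algebra of $\cA_J\cap\cA_i$, with a grading which splits its radical filtration. It is the quotient of $\sD_{i+1}$ by the ideal generated by the idempotents outside $\Lambda_i$.

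Let $P_x$ be the pro-object $(P_{x,i})_i$, and put:
\[
\sD^n(x,y)=\Hom(P_x\sh n,P_y)=\varprojlim_i\Hom(P_{x,i}\sh n,P_{y,i}).
\]
Up to isomorphism, $\Hom(P_x,-)$ is the only exact linear functor on $\cP$ which is one-dimensional on $X_x$ and zero on all other simple objects.

\begin{prop}\label{p:koszul}
There are isomorphisms $\Ext^n(\bL_x,\bL_y)\simeq\sD^n(x,y)$ for $x,y\in\Lambda$, compatible with composition.
\end{prop}

\begin{proof}
Theorem \ref{t:svv} and Proposition \ref{p:compare} give an isomorphism $\sE_i\simeq\sD_i$ matching idempotents. Both gradings split the radical filtrations, so passing to associated graded algebras makes this isomorphism graded. Let $\on{Iso}_i\neq\emptyset$ be the set of graded isomorphisms matching idempotents. By Lemma \ref{l:limit}, it is enough to choose elements of these sets compatibly.

Let $x,y\in\Lambda_i$. The map $\Ext^1_{A_{i+1}}(\bL_x,\bL_y)\to\Ext^1_{A_i}(\bL_x,\bL_y)$ is injective, because a non-split extension between simple objects that survive in a Serre quotient stays non-split. Its source and target have the same dimension, as one sees from $\sD_{i+1}$ and $\sD_i$. So it is bijective, and $\sE_{i+1}\to\sE_i$ is surjective. The kernel contains the ideal generated by the idempotents outside $\Lambda_i$. Comparing dimensions with $\sD_i$ again, the two are equal.

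We therefore have restriction maps $\on{Iso}_{i+1}\to\on{Iso}_i$. Each $\on{Iso}_i$ is a torsor under a linear algebraic group of automorphisms of $\sD_i$, and restriction is equivariant for a homomorphism of algebraic groups. For fixed $i$, the images of the $\on{Iso}_j$ with $j\geq i$ are nested orbits of a descending chain of closed subgroups, so they stabilize. Hence $\varprojlim\on{Iso}_i$ is non-empty.
\end{proof}

\subsection{}\label{ss:k} We need two facts about the Grothendieck group $K^{\Gd}(\cN)$ of equivariant coherent sheaves. Both follow from \cite{b03}.

\begin{enumerate}
\item[(K1)] A class $c$ is determined by the numbers $\dim(V\otimes\Gamma(c))^{\Gd}$ for $V\in\Rep(\Gd)$. Indeed, the derived direct images of line bundles on $\Nt$ give classes $a(\nu)$ for which this number is $\dim V(\nu)$, and those with $\nu$ dominant form a basis.
\item[(K2)] For a closed invariant subset $\Sigma\subset\cN$, the map $K^{\Gd}(\Sigma)\to K^{\Gd}(\cN)$ is injective. Indeed, both groups have bases of simple perverse coherent sheaves.
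\end{enumerate}

Define $\theta_\lambda=\sum_{w\in W_\lambda}\sgn(w)\,a(w\lambda-\lambda)$.

\begin{lem}\label{l:theta}
The class of $\on{gr}(U(\gd)/I_\lambda)$ is $\theta_\lambda$.
\end{lem}

\begin{proof}
We use standard facts on category $\cO$ for $\gd$, with $\rho$-shifted labels (see \cite{jantzen}). Since $\lambda$ is dominant and regular, the Verma module $M(\lambda)$ is projective, $I_\lambda$ annihilates its simple quotient $L(\lambda)$, and $U(\gd)/I_\lambda$ is the space of $\gd$-finite linear maps $M(\lambda)\to L(\lambda)$. The multiplicity of $V$ in this space is $[V^*\otimes L(\lambda):L(\lambda)]$. From $[L(\lambda)]=\sum_{w\in W_\lambda}\sgn(w)[M(w\lambda)]$, this equals $\sum_w\sgn(w)\dim V(w\lambda-\lambda)$. Now apply (K1).
\end{proof}

So $\theta_\lambda$ is a positive multiple of $[\cO_{\overline\bO}]$ plus a class supported on $\overline\bO\setminus\bO$. We call this multiple the \emph{rank} of $\theta_\lambda$.

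\begin{rthm}\label{t:rank}
For $\lambda=\rho/p$, the class $\theta_\lambda$ has rank one.
\end{rthm}

The proof, in Section \ref{s:rank}, is independent of Sections \ref{s:birth} and \ref{s:proof}.

\section{Birth of the centralizer}\label{s:birth}

\subsection{} For $Y,Y'\in\cP$, let $\cE^n(Y,Y')$ be the space of maps $Y\to Y'[n]$ in the \emph{non-equivariant} category $D^b\Coh(\Nt)$. This is a finitely generated $\Gd\times\bG_m$-equivariant module over $\cO(\cN)$, and:
\begin{equation}\label{eq:mult}
(V\otimes\cE^n(Y,Y'))^{\Gd}=\Ext^n_{\cA}(Y,V\otimes Y').
\end{equation}
In particular, $\cE^n(Y,Y')=0$ for $n<0$.

Put $R=\cE^0(X,X)$, and let $\Sigma\subset\cN$ be its support. Every $\cE^n(X,Y)$ is an $R$-module and is thus supported on $\Sigma$.

\begin{lem}\label{l:factor}
There are $\cO(\cN)$-modules $\cE^n_J(X,Y)$, vanishing for $n<0$, such that:
\[
\cE^n(X,Y)\simeq\bigoplus_j\cE_J^{n-j}(X,Y)\otimes H^j(\cB_J).
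\]
\end{lem}

\begin{proof}
The right adjoint to forgetting $\Gd$-equivariance sends $Y$ to $\cO(\Gd)\otimes Y$. By functoriality, $\cO(\cN)$ acts on this object by equivariant endomorphisms, and $\cE^n(X,Y)=\Ext^n_{\cA}(X,\cO(\Gd)\otimes Y)$ as modules. By Lemma \ref{l:euler}, $\cO(\Gd)\otimes Y$ is an ind-object of $\cA_J$. We now apply \eqref{eq:lh} to it. That decomposition is functorial, so it respects the action of $\cO(\cN)$.
\end{proof}

\begin{lem}\label{l:bound}
Let $\eta$ be the generic point of a component of $\Sigma$ of codimension $2d'$ in $\cN$. Then $\cE^n(X,Y)_\eta=0$ for all $n>2d'$ and $Y\in\cP$. Moreover, $d'\geq d$.
\end{lem}

\begin{proof}
Both $\Nt$ and the Gorenstein variety $\cN$ have trivial dualizing sheaves, and $\Nt$ is smooth. Grothendieck duality therefore gives:
\[
\RHom_{\Nt}(Y,X)\simeq\RHom_{\cO(\cN)}\big(\RHom_{\Nt}(X,Y),\cO(\cN)\big).
\]
The local ring at $\eta$ is Gorenstein of dimension $2d'$, and the modules $\cE^n(X,Y)_\eta$ have finite length. Hence $\cE^n(X,Y)_\eta$ is Matlis dual to $\cE^{2d'-n}(Y,X)_\eta$, which vanishes for $n>2d'$.

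By Lemma \ref{l:factor}, $\cE^{2d}(X,X)_\eta$ contains $R_\eta\otimes H^{2d}(\cB_J)\neq0$. Thus $d\leq d'$.
\end{proof}

\subsection{} We can now prove the vanishing statement on which everything rests.

\begin{prop}\label{p:vanish}
The orbit $\bO$ is an open subset of $\Sigma$. At its generic point $\eta$, the module $R_\eta$ has length one, and $\cE^1(X,Y)_\eta=0$ for all $Y\in\cP$.
\end{prop}

\begin{proof}
By \eqref{eq:mult}, Lemma \ref{l:euler} and (K1), we have:
\[
\sum_n(-1)^n[\cE^n(X,X)]=|W_J|\,\theta_\lambda.
\]
By (K2), this holds in $K^{\Gd}(\Sigma\cup\overline\bO)$. The orbit $\bO$ has codimension $2d$, so by Lemma \ref{l:bound} it is open in $\Sigma\cup\overline\bO$. We may therefore take lengths at $\eta$, and the Rank Theorem gives:
\begin{equation}\label{eq:length}
\sum_n(-1)^n\on{length}\cE^n(X,X)_\eta=|W_J|.
\end{equation}
In particular, $\bO\subset\Sigma$.

Lemma \ref{l:bound} now applies at $\eta$ with $d'=d$. For $n>0$, the module $\cE^n_J(X,Y)_\eta$ is a summand of $\cE^{n+2d}(X,Y)_\eta=0$. Consequently:
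\[
\cE^n(X,Y)_\eta\simeq\cE^0(X,Y)_\eta\otimes H^n(\cB_J).
\]
This vanishes for $n=1$. It also shows that the left hand side of \eqref{eq:length} is $|W_J|\cdot\on{length}R_\eta$.
\end{proof}

\subsection{} Let $j:\Omega\to\cN$ be the inclusion of the open complement of $\Sigma\setminus\bO$. By Proposition \ref{p:vanish} and equivariance, $j^*R$ is the structure sheaf of the reduced orbit $\bO$, and $j^*\cE^1(X,Y)=0$.

The stabilizer of $e$ in $\Gd\times\bG_m$ is $Z\rtimes\bG_m$, where $\bG_m$ is embedded by $t\mapsto(t^{-h},t)$. So equivariant coherent $j^*R$-modules are the same as finite-dimensional representations of $Z\rtimes\bG_m$. We obtain an \emph{exact} functor:
\[
F:\cP\longrightarrow\Rep(Z\rtimes\bG_m),\qquad F(Y)=j^*\cE^0(X,Y).
\]
It commutes with $\sh1$ and sends $X$ to the trivial representation.

\begin{thm}\label{t:quotient}
The functor $F$ induces an equivalence $\cP/\on{Ker}(F)\simeq\Rep(Z\rtimes\bG_m)$.
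\end{thm}

\begin{proof}
Consider $F_0=\cE^0(X,-)$ as a functor to finitely generated $\Gd\times\bG_m$-equivariant right $R$-modules, so that $F=j^*F_0$. For $V\in\Rep(\Gd\times\bG_m)$ we have:
\[
\Hom_{\cP}(V\otimes X,Y)=\Hom(V\otimes R,F_0(Y)).
\]
Since $R$ is Noetherian, every module has a presentation by modules $V\otimes R$. Hence $F_0$ has a left adjoint $T$, with $T(V\otimes R)=V\otimes X$.

The unit gives a map $j^*\to FT$. It is an isomorphism on the modules $V\otimes R$ and both functors are right exact, so it is always an isomorphism. By the triangle identity, $F$ then inverts the counit $TF_0(Y)\to Y$.

The functor induced by $F$ on the quotient is faithful because $F$ is exact. It is essentially surjective because $j^*$ is. For fullness, take a map $\varphi:F(Y)\to F(Y')$. Restriction to an open subset is a Serre quotient functor, so $\varphi$ is represented by a diagram $F_0(Y)\leftarrow M\to F_0(Y')$ whose first arrow is inverted by $j^*$. By adjunction we get $Y\leftarrow T(M)\to Y'$. The first arrow here is inverted by $F$, so this diagram is a morphism in $\cP/\on{Ker}(F)$, and its image is $\varphi$.
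\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{} The simple objects of $\Rep(Z\rtimes\bG_m)$ are the representations $E\sh a$ of its reductive quotient $Z_0\times\bG_m$. By Theorem \ref{t:quotient}, for each irreducible representation $E$ of $Z_0$ there are unique $x(E)\in\Lambda$ and $a_E\in\bZ$ with $F(X_{x(E)})\simeq E\sh{a_E}$. We define $\bL_E=\bL_{x(E)}$. These modules are pairwise non-isomorphic, and $x(\mathrm{triv})=x_0$.

\subsection{} The functor $Y\mapsto\Hom_{Z_0\times\bG_m}(E\sh{a_E},F(Y))$ is exact, is one-dimensional on $X_{x(E)}$, and kills the other simple objects of $\cP$. By Section \ref{ss:proj}, it is isomorphic to $\Hom(P_{x(E)},-)$.

Composition with a Serre quotient functor does not change natural transformations. Maps between the $P_{x(E)}\sh n$ can therefore be computed in $\Rep(Z\rtimes\bG_m)$. There the functor $\Hom_{Z_0\times\bG_m}(E\sh a,-)$ is pro-represented by the modules $(U(\fu)/U(\fu)_{>m})\otimes E\sh a$. The group $\bG_m$ acts on $\fu_j$ with weight $-j$. We conclude that, compatibly with composition:
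\begin{equation}\label{eq:almost}
\sD^n(x(E),x(E'))\simeq\Hom_{Z_0}\big(E,U(\fu)_{\epsilon(n+a_E-a_{E'})}\otimes E'\big),
\end{equation}
where $\epsilon=\pm1$ depends only on the generator $\sh1$.

\subsection{} It remains to remove $\epsilon$ and the $a_E$. If $e=0$, then $\fu=0$ and $\epsilon$ is irrelevant. Otherwise $e$ is a non-zero element of $U(\fu)_2^{Z_0}$. Since $\sD^n=0$ for $n<0$, this forces $\epsilon=1$.

Put $c_m=\dim\Hom_{Z_0}(E,U(\fu)_m\otimes E')$ and $a=a_E-a_{E'}$. Each $\fu_j$ is the multiplicity space of an irreducible $\mathfrak{sl}_2$-module in $\gd$, so the Killing form makes it a self-dual representation of $Z_0$. Hence $c_m$ is symmetric in $E$ and $E'$. By Proposition \ref{p:koszul} and contragredient duality, so is the dimension of the left hand side of \eqref{eq:almost}. Thus $c_{n+a}=c_{n-a}$ for all $n\in\bZ$. As $c_m=0$ for $m<0$, either $a=0$ or all $c_m$ vanish. In both cases we may delete $a$ from \eqref{eq:almost}.

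Proposition \ref{p:koszul} now gives the second assertion of Theorem \ref{t:main}. For trivial $E$ and $E'$ we obtain the opposite algebra of $U(\fu)^{Z_0}$, which the antipode identifies with $U(\fu)^{Z_0}$. \qed

\subsection{} We turn to Corollary \ref{c:main}. The PBW filtration on $U(\fu)^{Z_0}$ has associated graded $\on{Sym}(\fu)^{Z_0}$, which is a finitely generated commutative domain. The element $(-1)^h\in Z_0$ acts on $U(\fu)_n$ by $(-1)^n$. This proves (1).

For (2), let $\mathbb M=\on{Ker}(\bV\to\bL)$. The functor $\Hom(\bV,-)$ takes the generalized $0$-eigenspace of $L_0$, and $\Hom(-,\bV^\vee)$ takes its dual. So $\bV$ is projective, its contragredient $\bV^\vee$ is injective, and $\Hom(\mathbb M,\bV^\vee)=0$. It follows that:
\[
\Ext^1(\bL,\bL_y)=\Hom(\mathbb M,\bL_y),\qquad\Ext^2(\bL,\bL)=\Hom(\mathbb M,\mathbb M^\vee).
\]
Let $m_y$ be the dimension of the first group. Maps $\mathbb M\to\mathbb M^\vee$ which factor through semisimple modules give $\dim\Ext^2(\bL,\bL)\geq\sum_ym_y^2$. The reverse inequality holds because the $\sE_i$ are generated in degrees $0$ and $1$, and their $\Ext^1$ groups agree with those of $\cC$ by the proof of Proposition \ref{p:koszul}. Finally, $U(\fu)_2\simeq\fu_2\oplus\on{Sym}^2\fu_1$ as representations of $Z_0$. \qed

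\section{Proof of the Rank Theorem}\label{s:rank}

\subsection{} Let $M\subset\Gd$ be a Levi subgroup whose roots contain $\Pd_\lambda$. Section \ref{ss:k} applies equally to $M$. It gives a class $\theta^M_\lambda$ on the nilpotent cone $\cN_M$, with an open orbit $\bO_M$ in its support. These depend only on the restriction of $\lambda$ to the derived Lie algebra, up to the Weyl group of $M$. Let $P$ be any parabolic subgroup with Levi factor $M$, and let $\mathfrak n$ be the nilradical of its Lie algebra.

\begin{lem}\label{l:induce}
The orbit $\bO$ is induced from $\bO_M$. The rank of $\theta_\lambda$ is the rank of $\theta^M_\lambda$ times the degree of the map $\Gd\times^P(\overline\bO_M+\mathfrak n)\to\overline\bO$.
\end{lem}

\begin{proof}
Pulling back to $\Gd\times^P(\cN_M+\mathfrak n)$ and pushing forward to $\cN$ defines a map $K^M(\cN_M)\to K^{\Gd}(\cN)$. By base change it sends $a(\nu)$ to $a(\nu)$, and hence $\theta^M_\lambda$ to $\theta_\lambda$.

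The variety $\Gd\times^P(\overline\bO_M+\mathfrak n)$ maps generically finitely onto the closure of the induced orbit. Classes supported on the boundary of $\bO_M$ go to classes supported on the boundary of that orbit, for dimension reasons. The class $[\cO_{\overline\bO_M}]$ goes to a class whose generic rank is the degree. We conclude by (K2).
\end{proof}

The same lemma holds for a pair of nested Levi subgroups. For $e$ in $\bO_M+\mathfrak n$, the degree is the index of $Z\cap P$ in $Z$. It equals one in each of the following standard situations (see \cite{cm}, \cite{namikawa}).

\begin{enumerate}
\item[(B1)] The centralizer of $e$ in the adjoint group is connected. This always holds in type $A$.
\item[(B2)] We have $\bO_M=0$, the element $e$ is even, and $P$ is its Jacobson-Morozov parabolic.
\item[(B3)] We induce $0\times\bO'$ from $\mathfrak{gl}_j\times\fg'$ in an orthogonal or symplectic Lie algebra, and adding $2$ to the first $j$ parts of the Jordan type of $\bO'$ (padded with zeros) again gives an orthogonal, respectively symplectic, partition. This partition is then the Jordan type of the induced orbit.
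\end{enumerate}

\subsection{}\label{ss:base} The induction starts from two kinds of data of rank one. If $\lambda$ restricts to the half-sum of positive roots of $M$, then $\theta^M_\lambda$ is the class of the structure sheaf of the origin, by Lemma \ref{l:theta}.

Next, for a rigid nilpotent orbit, \cite{lmbm} constructs a canonical quantization of its ring of functions. The kernel of the map from the enveloping algebra is a maximal ideal (\cite{lmbm}, \cite{mbm}). It has multiplicity one along the orbit, since the quotient embeds in the quantization. By Lemma \ref{l:theta}, the rank is therefore one whenever $\lambda$ is the infinitesimal character of such an ideal. We need the following values, taken from \cite{lmbm} Chapter 8 and Table D.1.
\[
\begin{array}{l|l|l}
\text{Lie algebra}&\text{infinitesimal character}&\text{rigid orbit}\\\hline
\fsp_t,\ t\geq4&\frac12(t-1,\dots,3,1)&(2,1^{t-2})\\
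\fso_{2c+1}&\frac12(c,\dots,2,1)&(2^c,1),\ c\text{ even};\quad(2^{c-1},1^3),\ c\text{ odd}\\
\fso_{2c+2},\ c\geq3&\frac12(c,\dots,1,0)&(3,2^{c-2},1^3),\ c\text{ even};\quad(3,2^{c-1},1),\ c\text{ odd}\\
G_2&\frac13(3,1),\ \frac12(1,1)&A_1,\ \tilde A_1\\
F_4&\frac12(1,1,2,2),\ \frac14(1,1,2,2),\ \frac13(1,1,1,1)&A_1,\ A_2+\tilde A_1,\ \tilde A_2+A_1\\
E_6&\rho/2,\ \rho/3&3A_1,\ 2A_2+A_1\\
E_7&\rho/2,\ \rho/3&4A_1,\ 2A_2+A_1\\
E_8&\rho/2,\ \rho/3,\ \rho/4,\ \rho/5&4A_1,\ 2A_2+2A_1,\ 2A_3,\ A_4+A_3
\end{array}
\]
Coordinates are the standard ones in classical types, and are with respect to fundamental weights for $G_2$ and $F_4$.

The classical rows also give rank one, with the indicated orbit, for $\fsp_2$, $\fso_4$ and $\fso_6$. In these cases one induces from the zero orbit of the Levi subgroup spanned by the integral roots and uses (B1). We assign the partition $(1,1)$ to the zero orbit of $\fso_2$.

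\subsection{} For $\gd=\mathfrak{sl}_n$, write $n=cp+s$ with $0\leq s<p$. Sorting the coordinates of $\lambda$ modulo $\bZ$ gives $s$ strings of length $c+1$ and $p-s$ strings of length $c$, each with step $1$. So $\lambda$ restricts to the half-sum of positive roots of the corresponding Levi subgroup. By (B1) the rank is one, and $\bO$ has Jordan type $(p^c,s)$.

\subsection{} Let $\gd$ be orthogonal or symplectic of rank $n$. The coordinates of $\lambda$ are the $n$ largest terms of an arithmetic progression which is symmetric about $0$ and has $N$ terms and step $1/m$, as follows.
\[
\begin{array}{l|l|l|l}
\fg&\gd&N&m\\\hline
\fso_{2n}&\fso_{2n}&2n-1&p\\
\fso_{2n+1},\ q\text{ even}&\fso_{2n+1}&2n&p\ \text{(odd)}\\
\fsp_{2n},\ q\text{ even}&\fsp_{2n}&2n+1&p\ \text{(odd)}\\
\fso_{2n+1},\ q\text{ odd}&\fsp_{2n}&2n&p\\
\fsp_{2n},\ q\text{ odd}&\fso_{2n+1}&2n+1&2p
\end{array}
\]
Sort the progression modulo $\bZ$ into $m$ strings with step $1$. Each has length $c$ or $c+1$, where $c=\lfloor N/m\rfloor$. Two different strings exchanged by negation contribute a factor $\mathfrak{gl}_c$ or $\mathfrak{gl}_{c+1}$, on which $\lambda$ is the half-sum of positive roots up to a central shift. The strings stable under negation contribute one factor $\fg'$ of the same classical type as $\gd$. The product of these factors is a Levi subalgebra containing $\Pd_\lambda$.

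If $m$ is odd, there is one stable string, of length $t\in\{c,c+1\}$ with $t\equiv N\bmod 2$. If $m$ is even and $N$ is odd, there are two, of lengths $c$ and $c+1$. If $m$ and $N$ are even, there are none. This gives the following possibilities for $\fg'$ and the restriction $\lambda'$ of $\lambda$.
\[
\begin{array}{l|l|l}
\text{case}&\fg'&\lambda'\\\hline
\gd\text{ orthogonal},\ m\text{ odd}&\fso_{t+1}&\text{half-sum of positive roots}\\
\gd=\fsp_{2n},\ N\text{ odd}&\fsp_{t-1}&\text{half-sum of positive roots}\\
\gd=\fsp_{2n},\ N\text{ even},\ m\text{ odd}&\fsp_t&\frac12(t-1,\dots,3,1)\\
\gd=\fsp_{2n},\ N\text{ even},\ m\text{ even}&0&\\
\gd=\fso_{2n+1},\ m\text{ even}&\fso_{2c+1}&\frac12(c,\dots,2,1)\\
\gd=\fso_{2n},\ m\text{ even}&\fso_{2c+2}&\frac12(c,\dots,1,0)
\end{array}
\]
In each case Section \ref{ss:base} gives rank one and specifies an orbit $\bO'$ in $\fg'$.

We now induce across the general linear factors one at a time. Each step adds $2$ to the first $c$ or $c+1$ parts. In the orthogonal cases, $\bO'$ has at least $c+1$ non-zero parts, and its even parts are among the first $c$. In the symplectic cases, its odd parts are among the first $c$. So at every step, the parts which must occur with even multiplicity all increase by $2$, and no new such parts appear. Thus (B3) applies at every step, and the rank is one.

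\subsection{} Finally, let $\gd$ be exceptional. If $\Pd_\lambda=\emptyset$, then $\bO$ is regular and (B2) applies. If $p=1$ and $\Pd=\Phi$, then $\bO=0$ and the rank is one.

The remaining cases are read off from tables of roots by height. When $\Pd=\Phi$, we have $\langle\lambda,\beta^\vee\rangle=\on{ht}(\beta^\vee)/p$; the resulting subsystems are classified in \cite{polo}. Otherwise this pairing is $\on{ht}(\beta)/p$ for short $\beta\in\Pd$ and $\on{ht}(\beta)/rp$ for long $\beta$. Below, a tilde indicates short roots, and only values of $p$ prime to $q$ are considered.
\[
\begin{array}[t]{l|l|l|l}
\gd&p&\Pd_\lambda&\bO\\\hline
E_6&9\text{--}11&A_1&E_6(a_1)\\
&8&2A_1&D_5\\
&6,7&3A_1&E_6(a_3)\\
&5&A_2+2A_1&A_4+A_1\ \dagger\\
&4&2A_2+A_1&D_4(a_1)\\\hline
E_7&14\text{--}17&A_1&E_7(a_1)\\
&12,13&2A_1&E_7(a_2)\\
&10,11&(3A_1)'&E_7(a_3)\\
&9&4A_1&E_6(a_1)\\
&8&A_2+2A_1&E_7(a_4)\\
&7&A_2+3A_1&A_6\\
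&6&2A_2+A_1&E_7(a_5)\\
&5&A_3+A_2+A_1&A_4+A_2\\
&4&A_4+A_2&A_3+A_2+A_1
\end{array}
\]
\[
\begin{array}[t]{l|l|l|l}
\gd&p&\Pd_\lambda&\bO\\\hline
E_8&24\text{--}29&A_1&E_8(a_1)\\
&20\text{--}23&2A_1&E_8(a_2)\\
&18,19&3A_1&E_8(a_3)\\
&15\text{--}17&4A_1&E_8(a_4)\\
&14&A_2+2A_1&E_8(b_4)\\
&12,13&A_2+3A_1&E_8(a_5)\\
&10,11&2A_2+2A_1&E_8(a_6)\\
&9&A_3+A_2+A_1&E_8(b_6)\\
&7&A_4+A_2+A_1&A_6+A_1\ \dagger\\
&6&A_4+A_3&E_8(a_7)\\\hline
F_4&6\text{--}8\ (q\text{ odd});\ \ 9,11\ (q\text{ even})&\tilde A_1&F_4(a_1)\\
&5\ (q\text{ odd});\ \ 7\ (q\text{ even})&A_1+\tilde A_1&F_4(a_2)\\
&4\ (q\text{ odd})&\tilde A_2&B_3\\
&3\ (q\text{ odd});\ \ 5\ (q\text{ even})&\tilde A_2+A_1&F_4(a_3)\\\hline
G_2&2,3\ (3\nmid q);\ \ 4,5\ (3\mid q)&\tilde A_1&G_2(a_1)
\end{array}
\]
In every row, $\Pd_\lambda$ is the root system of a Levi subgroup, and $\lambda$ pairs to $1$ with each of its simple coroots. So we may induce from the zero orbit. In the unmarked rows, the listed orbit is even, and the zeros of its weighted Dynkin diagram span this Levi subgroup up to conjugacy. Thus (B2) applies. In the two rows marked $\dagger$, the induced orbit has connected centralizer, and (B1) applies. For the diagrams and component groups see \cite{cm} Chapter 8, and for the induced orbits see \cite{dge}.

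\subsection{} The tables omit the following values:
\begin{itemize}
\item $p=2,3$ for $E_6$ and $E_7$, and $p=2,3,4,5,8$ for $E_8$;
\item $p=1,2$ for $F_4$ with $q$ odd, and $p=3$ for $F_4$ with $q$ even;
\item $p=1$ for $G_2$ with $3\nmid q$, and $p=2$ for $G_2$ with $3\mid q$.
\end{itemize}
Apart from $(E_8,p=8)$, these are exactly the exceptional entries of Section \ref{ss:base}.

For $E_8$ and $p=8$, the system $\Pd_\lambda$ has type $A_3+A_2+2A_1$. Six of its simple roots have height $8$. The seventh has height $16$ and spans one of the factors $A_1$. This system lies in a Levi subgroup of type $D_5+A_2$. Up to conjugacy, $\lambda$ restricts to $\frac12(4,3,2,1,0)$ on $D_5$ and to the half-sum of positive roots on $A_2$. By Section \ref{ss:base}, the rank for this Levi subgroup is one, with orbit $(3,2^2,1^3)\times0$. The induced orbit is $A_7$ \cite{dge}, whose centralizer is connected. So (B1) applies, and the Rank Theorem is proved. \qed

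\end{document}
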